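\documentclass{article}

\usepackage[T1]{fontenc}
\usepackage{mathtools,amsthm,amssymb}
\usepackage[comma,authoryear]{natbib}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}

\newcommand{\dif}{\mathrm{d}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\numberwithin{equation}{section}

\begin{document}

\title{Mixing times and cutoff of piecewise deterministic sampling algorithms in high dimensions}
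\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the total variation mixing time, including its leading constant, of the Bouncy Particle Sampler (BPS) and of a Forward Event-Chain sampler (FEC) as the dimension $d$ tends to infinity, and we prove that both exhibit cutoff. The target is any strongly log-concave distribution with bounded condition number. No product form, symmetry or bound on third derivatives is assumed, and the refreshment rate may be anything from a constant to $\sqrt d$ divided by a power of $\log d$. The mixing time is an explicit integral of the heat capacity of the target. The reason is that both samplers reach equilibrium quickly along the level sets of the density and then obey Newton's law of cooling. With a constant refreshment rate BPS needs order $d^{3/2}\log d$ events on every such target. FEC needs at most $(\frac12+o(1))\,d\log d$ events whatever the condition number, and $(\frac14+o(1))\,d\log d$ on Gaussian targets.
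\end{abstract}

\section{Introduction}

Samplers built from piecewise deterministic Markov processes (PDMPs, \citealp{Davis}) travel along straight lines and change velocity at random events. Two prominent examples are the Bouncy Particle Sampler (BPS) of \citet{PdW} and \citet{BVD}, and the Forward Event-Chain sampler (FEC) of \citet{MDS}. How long do they take to reach equilibrium when the dimension $d$ is large and the starting distribution is poor?

Two lines of work bear on this question. Scaling limits give exact constants, but concern a few summary statistics of a stationary process, mostly for Gaussian or weakly dependent targets \citep{BKR,DPBD,SK}; see \citet{Survey} for a survey. Hypocoercivity applies to general targets and to the whole law, but gives upper bounds that do not identify the leading constant \citep{ADNR,LW,LLa,LLb,LLc}. Neither decides whether there is \emph{cutoff} \citep{AD}, that is, whether the distance to equilibrium falls from one to zero in a time negligible compared with the mixing time. Cutoff is known for overdamped Langevin diffusions in convex potentials under the product condition \citep{Salez}. That proof rests on non-negative curvature, which is not available for PDMPs. We know of no cutoff theorem for BPS or FEC in high dimensions.

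We settle both questions for well-conditioned log-concave targets, over a wide range of refreshment rates. Our starting point is an idea of \citet{BKR}, developed there for stationary processes. The time derivative of the negative log-density, which they call the angular momentum, behaves as a fast one-dimensional Markov process. Its square is unchanged by a reflection, and as a result the log-density moves very slowly. We show that far from equilibrium, and for general targets, the log-density is the \emph{only} slow variable and determines the total variation mixing time.

\subsection{Piecewise deterministic Markov processes}

The target has density proportional to $\exp(-\Psi(\xi))$ on $\RR^d$, where $\Psi$ is smooth and
\begin{equation}\label{eq:hess}
I\preceq\nabla^2\Psi\preceq\kappa I,\qquad \Psi(0)=\min\Psi=0 .
\end{equation}
No constant below depends on higher derivatives. Let $\cN$ be the standard normal law on $\RR^d$. For a position $\xi$ and a velocity $v$ put
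\[
S=\langle\nabla\Psi,v\rangle,\quad h=\nabla^2\Psi[v,v],\quad B=\|\nabla\Psi\|^2,\quad
n=\frac{\nabla\Psi}{\sqrt B},\quad z=\langle n,v\rangle,\quad v^\perp=v-zn .
\]
Between events the process $(\xi_t,v_t)$ follows $\dot\xi=v$, $\dot v=0$, so that $\dot\Psi=S$ and $\dot S=h$. Events are of two kinds. Refreshments occur at a constant rate $\rho$ and redraw $v$ from $\cN$. Bounces occur at rate $S^+=\max\{S,0\}$.

\subsubsection{Bouncy Particle Sampler}

A bounce replaces $v$ by $v^\perp-zn$. Our velocities have length about $\sqrt d$, so our rate $\rho$ corresponds to the rate $\rho/\sqrt d$ in the unit speed convention of \citet{BKR}.

\subsubsection{Forward Event-Chain sampler}

A bounce replaces $v$ by $v^\perp-\zeta n$, where $\zeta$ is an independent Rayleigh variable, with density $re^{-r^2/2}$ on $r>0$. This is the version of the method in which the normal component is redrawn and the tangential component is left to the refreshments.

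\subsection{Finite dimensional properties}

Let $\bar w(\xi)=\int w(\xi,v)\cN(\dif v)$ and let $Q$ be the bounce kernel. The generator is
\[
Lw=\langle v,\nabla_\xi w\rangle+S^+(Qw-w)+\rho(\bar w-w),
\]
and we write $P_t$ for the semigroup. For a \emph{temperature} $\theta>0$ let $\pi_\theta=Z_\theta^{-1}e^{-\Psi/\theta}\dif\xi$ and $\Pi_\theta=\pi_\theta\otimes\cN$. Both samplers preserve $\Pi=\Pi_1$ \citep{DGM,MDS}.

All our initial laws have a bounded density with respect to $\Pi$. The density $f=f_t$ at time $t$ obeys the same bound and solves, along straight lines,
\[
\partial_tf+\langle v,\nabla_\xi f\rangle=S^-(Q^*f-f)+\rho(\bar f-f).
\]
Here $S^-=(-S)^+$, and $Q^*f(\xi,v)$ equals $f(\xi,v^\perp-zn)$ for BPS and $\EE f(\xi,v^\perp+\zeta n)$ for FEC. The chain rule and the identity $\Pi(S^+g)=\Pi(S^-Q^*g)$ give, for convex $\Upsilon\in C^1$,
\begin{equation}\label{eq:dissip}
-\frac{\dif}{\dif t}\Pi(\Upsilon(f))
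=\Pi\Big(S^-\big\{Q^*\Upsilon(f)-\Upsilon(f)-\Upsilon'(f)(Q^*f-f)\big\}\Big)+\rho\,\Pi\big(\Upsilon'(f)(f-\bar f)\big).
\end{equation}

The target enters our results through three functions of the temperature:
\[
u(\theta)=\pi_\theta(\Psi),\qquad \cC(\theta)=u'(\theta)=\theta^{-2}\Var_{\pi_\theta}(\Psi),\qquad a(\theta)=\pi_\theta(\Delta\Psi)=\theta^{-1}\pi_\theta(B).
\]
We call $\Psi$ the energy and $\cC$ the \emph{heat capacity}. Both $\cC$ and $a$ are of order $d$ (Lemma \ref{lem:static}), and $u$ is an increasing bijection of $(0,\infty)$. Write $\Theta=u^{-1}$, $A=a\circ\Theta$, $u_1=u(1)$ and $a_1=a(1)$.

\subsection{Summary of the main results}

Define
\begin{equation}\label{eq:N}
N_\pm=\int_{d^{-1/2}}^{1/2}\cC(1\pm s)\,\frac{\dif s}{s},\qquad
\lambda=\begin{cases}\rho/2&\text{for BPS},\\ \sqrt{a_1/(2\pi)}&\text{for FEC},\end{cases}\qquad \tau=\frac d\lambda .
\end{equation}
The numbers $N_\pm$ are of order $d\log d$. On the time scale $\tau$ the energy follows an ordinary differential equation (Theorem \ref{thm:cooling}). A sampler started at too low or too high an energy has cutoff at time $N_-/\lambda$ or $N_+/\lambda$, respectively (Theorem \ref{thm:cutoff}). Table \ref{tab:main} lists the resulting costs.

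\begin{table}[ht!]
\centering
\begin{tabular}{lccc}
Method & Mixing time & Expected events & Events for $\cN$, $\rho=1$\\
\hline
BPS & $2N_\pm/\rho$ & $\sqrt{2a_1/\pi}\,N_\pm/\rho$ & $(8\pi)^{-1/2}d^{3/2}\log d$\\
FEC & $\sqrt{2\pi/a_1}\,N_\pm$ & $N_\pm$ & $\frac14d\log d$
\end{tabular}
\caption{Cost of reaching equilibrium, up to a factor $1+o(1)$ (Theorem \ref{thm:cutoff} and Corollary \ref{cor:events}).}
\label{tab:main}
\end{table}

For comparison, the $L^2$ rate of \citet{LW} bounds the mixing time of BPS from our starting laws by $O(d^2/\rho)$. \citet{LLb} prove the upper bound $O(\sqrt d\log d)$ for BPS with tuned refreshment. \citet{SK} obtain a stationary limit for the energy of FEC under the standard normal target. Our upper and lower bounds agree to first order for every target satisfying \eqref{eq:hess}.

\section{High-dimensional properties}\label{sec:main}

We consider a sequence of targets, rates and initial laws indexed by $d\to\infty$, with $\kappa$ fixed. We assume that
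\begin{equation}\label{eq:rho}
1\le\rho\le\varepsilon\sqrt d,\qquad \varepsilon=(\log d)^{-K},
\end{equation}
where $K$ is a sufficiently large absolute constant. Rescaling $\xi$ and enlarging $\kappa$ covers any other constant lower bound on $\rho$.

The initial law is $\mu_0=q_0\otimes\cN$, and $\mu_t=\mu_0P_t$. We call the start \emph{feasible} if, for a fixed $M$,
\begin{equation}\label{eq:feasible}
q_0\le e^{Md}\pi_1,\qquad \int\|\nabla q_0\|\le d^M ,
\end{equation}
where the integral is the total variation of the Lebesgue density of $q_0$. A feasible start is \emph{cold} if $q_0(\Psi\le u_1-\delta d)\to1$ for a fixed $\delta>0$, and \emph{hot} if $q_0(\Psi\ge u_1+\delta d)\to1$.

\begin{remark}[Proof strategy]
We first use entropy production to show that the law is nearly in equilibrium given the energy. This follows the plan of \citet{GPV} for hydrodynamic limits, with an optimal transport argument in place of their block estimates. We then add to $\Psi$ a function of the angular momentum, chosen so that the sum has an explicit drift. Iterating these two steps brings the logarithm of the density down to a power of $\log d$. An $L^2$ estimate finishes the proof.
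\end{remark}

\subsection{Asymptotic limit of the negative log-density}

Let $\Phi_t$ be the flow of $\dot y=b(y)$, where
\begin{equation}\label{eq:b}
b(y)=\frac\rho2\big(1-\Theta(y)\big)\quad\text{for BPS},\qquad
b(y)=\sqrt{\frac{2A(y)}{\pi}}\Big(1-\sqrt{\Theta(y)}\Big)\quad\text{for FEC}.
\end{equation}
The first result is proved in Appendix \ref{app:cooling}.

\begin{thm}\label{thm:cooling}
Assume \eqref{eq:hess} and \eqref{eq:rho}. For either sampler, any feasible start and any fixed $T$,
\[
\sup_{t\le T\tau}\ d^{-1}\,\EE\big|\Psi(\xi_t)-\Phi_t(\Psi(\xi_0))\big|\longrightarrow0 .
\]
\end{thm}

In terms of $\theta=\Theta(y)$, the equation for BPS reads $\cC(\theta)\dot\theta=\lambda(1-\theta)$, which is Newton's law of cooling. The equation for FEC has the same form to first order in $\theta-1$.

\subsection{Cutoff}

At equilibrium $\Theta(\Psi)$ fluctuates by about $d^{-1/2}$. Up to $O(\tau)$, the time the cooling law takes to come that close to $1$ is $N_\pm/\lambda$. Our main result, proved in Appendix \ref{app:cutoff}, says that this is the mixing time
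\[
\tmix(\gamma)=\inf\{t:\|\mu_t-\Pi\|_{\TV}\le\gamma\}.
\]

\begin{thm}\label{thm:cutoff}
Assume \eqref{eq:hess} and \eqref{eq:rho}, and fix $\gamma\in(0,1)$. The following hold for both samplers.
\begin{enumerate}
\item[(i)] For a cold start (sign $-$) or a hot start (sign $+$),
\[
\tmix(\gamma)=\frac{N_\pm+O(d\log\log d)}{\lambda}.
\]
In particular $\tmix(\gamma)/\tmix(1-\gamma)\to1$, so there is cutoff.
\item[(ii)] For every feasible start, $\tmix(\gamma)\le\lambda^{-1}\big(\max\{N_+,N_-\}+O(d\log\log d)\big)$.
\end{enumerate}
\end{thm}

The lower bound uses an event that depends on $\Psi(\xi_t)$ alone, so it is not caused by including the velocity in the distance. For large $M$ there are both cold and hot starts (Section \ref{sec:examples}). The worst case over \eqref{eq:feasible} therefore also has cutoff, at time $\max\{N_+,N_-\}/\lambda$.

\begin{cor}\label{cor:events}
In Theorem \ref{thm:cutoff}(i), the expected number of events up to time $\tmix(\gamma)$ is
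\[
(1+o(1))\sqrt{a_1/(2\pi)}\;N_\pm/\lambda .
\]
For BPS this is of exact order $d^{3/2}\rho^{-1}\log d$. For FEC it equals $(1+o(1))N_\pm\le(\frac12+o(1))\,d\log d$.
\end{cor}

\subsection{Convergence from a warm start}

The last stage of convergence is covered by the next result, proved in Appendix \ref{app:warm}.

\begin{prop}\label{prop:warm}
Assume \eqref{eq:hess} and $1\le\rho\le\sqrt d$, and let $d$ be large. Let $\nu$ be a probability law with $\nu\le e^{R}\,\Pi$, where $2\le R\le\sqrt d$. For either sampler and $\gamma\in(0,1)$,
\[
\Big\|\frac{\dif(\nu P_t)}{\dif\Pi}-1\Big\|_{L^2(\Pi)}\le\gamma\qquad\text{for all }t\ge C\tau\log(R/\gamma),
\]
where $C$ depends only on $\kappa$.
\end{prop}

\section{Examples}\label{sec:examples}

For fixed $\sigma^2\le1/\kappa$, the centred normal law with covariance $\sigma^2I$ is feasible, and it is cold if $\sigma$ is small. The uniform law on the centred ball of radius $\sigma\sqrt d$ is feasible for any fixed $\sigma$. It is cold for small $\sigma$ and hot for large $\sigma$. These claims follow from $\|\xi\|^2\le2\Psi\le\kappa\|\xi\|^2$ and $d/(4\kappa^2)\le u_1\le d$.

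The integral \eqref{eq:N} is explicit in two cases.
\begin{enumerate}
\item[(i)] For a Gaussian target $\cC\equiv d/2$, whatever the covariance. Hence $N_\pm=\frac14d\log d+O(d)$.
\item[(ii)] For a product of $d$ copies of a fixed law, $\cC/d$ is a fixed smooth function. Hence $N_\pm=\frac12\Var_{\pi_1}(\Psi)\log d+O(d)$, and BPS mixes after about $\Var_{\pi_1}(\Psi)\log d$ refreshments.
\end{enumerate}

\section{Discussion}

For constant $\rho$, \citet{DPBD} showed that single coordinates of BPS move on a time scale that costs $O(d^{1/2})$ events. Corollary \ref{cor:events} shows that the burn-in at this rate is longer by a factor of order $d\log d$, for every target in our class. Redrawing the normal velocity at bounces saves a factor of order $\sqrt d/\rho$, and makes the leading cost independent of $\rho$.

Transient limits for Metropolis algorithms were obtained by \citet{CRR} and \citet{JLM}. \citet{ABKR} treat PDMPs in fixed dimension. Cutoff has been studied for underdamped Langevin dynamics at small noise \citep{LRS} and for independence samplers in high dimensions \citep{Brown}.

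Several of our tools come from earlier work. Pairing the velocity with an optimal transport displacement, to control entropy in a kinetic equation, is an idea of \citet{Lu}; see \citet{MW} and \citet{LLb} for entropy methods for PDMPs. Our additions are to localise in energy, to transport onto a sublevel set, and to cancel the normal component with the angular momentum. This removes the slow variable from the estimate. The ratio $B/\Delta\Psi$ that underlies our drift computation is the configurational temperature of statistical mechanics \citep{Rugh}. Proposition \ref{prop:warm} combines the functional of \citet{DMS} with a spectral profile argument \citep{GMT}. For BPS it is close to results of \citet{LW} and \citet{LLc}; the new case is FEC.

Our results have limitations. They exclude $\rho$ of order $\sqrt d$, the tuning recommended for BPS by \citet{BKR}. There the coordinates are as slow as the energy, and we do not expect a formula in terms of $\cC$ alone. The condition number is fixed, and the error terms depend on it. We count events, not the gradient evaluations needed to simulate them. Finally, the factor $\log\log d$ in the window is probably not needed.

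\appendix

\section{Some preliminary results}\label{app:prelim}

\subsection{Notation and entropy}

The constants $c,C$ depend only on $\kappa,M,\delta$, and $d$ is large. The symbol $\ell$ stands for $C(\log d)^k$, where $k$ is an absolute constant that may change from line to line and \emph{does not depend on $K$}. We take $K>8$ so large that $\ell\varepsilon^{1/8}\to0$ for the finitely many $\ell$ that occur. Put $\alpha=\lambda/\sqrt d=\sqrt d/\tau$. Then $1/(2\sqrt d)\le\alpha\le C$. For BPS $\alpha\le\varepsilon$, and for FEC $\alpha\ge c$.

By \eqref{eq:hess}, $\|\xi\|^2\le2\Psi\le B\le2\kappa\Psi$. The law $\pi_\theta$ satisfies the Poincar\'e, logarithmic Sobolev, Talagrand and Lipschitz concentration inequalities with the constants of a normal law of covariance $\theta I$ \citep{BGL}.

We write $H(\nu|\mu)$ for relative entropy and often use the entropy inequality $\nu(g)\le H(\nu|\mu)+\log\mu(e^g)$. For a law $\nu$ of $(\xi,v)$ let $H_\xi=H(\nu(\cdot|\xi)\,|\,\cN)$ and $H_v(\nu)=\nu(H_\xi)$. The functional $H_v$ is convex and is at most $H(\nu|\Pi)$. The entropy inequality gives, for unit vectors $\omega=\omega(\xi)$,
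\begin{equation}\label{eq:vel}
\|\nu(v|\xi)\|^2\le2H_\xi,\qquad \nu(\langle\omega,v\rangle^2|\xi)\le4H_\xi+2 .
\end{equation}

Let $\nu_t=\nu P_t$ have bounded density $f_t$. Apply \eqref{eq:dissip} with $\Upsilon(f)=f\log f$ to $f_t+s$, and let $s\downarrow0$. Jensen's inequality and the bound $x\log(x/y)-x+y\ge(\sqrt x-\sqrt y)^2$ yield
\begin{equation}\label{eq:budget}
\int_0^\infty\big(\rho H_v(\nu_t)+I_t\big)\dif t\le H(\nu|\Pi),
\end{equation}
where $I_t=\frac12\Pi\big(|S|(\sqrt{f_t}-\sqrt{Q^*f_t})^2\big)$ for BPS, and we set $I_t=0$ for FEC.

\subsection{The tempered targets}

\begin{lem}\label{lem:static}
For all $\theta>0$ we have $d/(4\kappa^2)\le\cC(\theta)\le d$ and $d\le a(\theta)\le\kappa d$. The following hold uniformly for $\theta$ in a compact subset of $(0,\infty)$, with $a=a(\theta)$.
\begin{enumerate}
\item[(i)] The function $X_\theta=|\sqrt B-\sqrt{\theta a}|+d^{-1/2}|\Delta\Psi-a|$ satisfies $\pi_\theta(e^{cX_\theta^2})\le2$. Also $|a'(\theta)|\le Cd$.
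\item[(ii)] Every law $\nu$ satisfies $\nu\big(\{(h-a)^2+(B-\theta a)^2\}\wedge d^2\big)\le Cd\,(1+H(\nu|\Pi_\theta))$.
\item[(iii)] If $y=u(\theta)$ and $\Omega_y=\{\Psi\le y\}$, then $\log Z_\theta+y/\theta\le\log\vol\Omega_y+C\log d$.
\end{enumerate}
\end{lem}

\begin{proof}
Under a log-concave density on $\RR^d$, the log-density has variance at most $d$ \citep{FMW}. Thus $\cC\le d$. The function $g=\langle\xi,\nabla\Psi\rangle\ge\|\xi\|^2$ has mean $\theta d$, and differentiating in $\theta$ gives $\Cov(\Psi,g)=\theta^2d$. The Poincar\'e inequality gives $\Var(g)\le4\kappa^2\theta^2d$. The lower bound on $\cC$ follows by Cauchy--Schwarz. The bounds on $a$ are immediate. Note also that $2u(\theta)\le\theta a(\theta)\to0$ as $\theta\to0$.

(i) The function $\sqrt B$ is $\kappa$-Lipschitz with second moment $\theta a$, so $\sqrt B-\sqrt{\theta a}$ is sub-Gaussian. Hence $\pi_\theta(|B-\theta a|>x)\le Ce^{-cx^2/d}$ for $x\le\kappa d$. For $|s|\le1/(2\kappa)$, the change of variables $\xi\mapsto\xi+s\nabla\Psi$ and Taylor's formula give
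\[
\pi_\theta\Big(\exp\big\{s(\Delta\Psi-B/\theta)-Cs^2(d+B)\big\}\Big)\le1 .
\]
Chernoff's bound on the set $\{B\le\theta a+d\}$ shows that $\Delta\Psi-B/\theta$ obeys the same tail bound as $B-\theta a$. So does $\Delta\Psi-a$, whose modulus never exceeds $\kappa d$. This proves the first claim. The second follows from $a'=\theta^{-2}\Cov(\Psi,\Delta\Psi)$.

(ii) Given $\xi$, Bernstein's inequality for Gaussian quadratic forms gives the same tail bound for $h-\Delta\Psi$. If $g$ is the integrand in (ii), it follows that $\Pi_\theta(e^{cg/d})\le2$. Now apply the entropy inequality.

(iii) Add to $\Psi$, under $\pi_\theta$, an independent exponential variable of mean $\theta$. The sum has density $x\mapsto e^{-x/\theta}\vol(\Omega_x)/(\theta Z_\theta)$, which is log-concave by Pr\'ekopa's theorem. Its mean is $y+\theta$ and its standard deviation $\sigma$ is of order $\sqrt d$. A log-concave density on $\RR$ is at least $c/\sigma$ within $\sigma/9$ of its mean \citep[Theorem 5.14]{LV}. Evaluate the density at $y$.
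\end{proof}

\subsection{A priori bounds}

\begin{lem}\label{lem:good}
There is an interval $J_0=[c_0d,C_0d]$, with $2c_0d\le u_1\le C_0d/2$, such that the set
\[
\cG=\{\Psi\in J_0,\ \|v\|^2\in J_0,\ |S|\le\sqrt d\log^2d\}
\]
satisfies $\sup_t\mu_t(\cG^c)\le Ce^{-\log^2d}$. Moreover $\sup_t\mu_t(e^{|S|/\sqrt d})\le C$, and each moment of $(\|\xi\|^2+\|v\|^2)/d$ is bounded uniformly in $t$ and $d$.
\end{lem}

\begin{proof}
We have $\mu_t\le e^{Md}\Pi$ and $\Pi\le\kappa^{d/2}\cN\otimes\cN$. Chi-squared tail bounds give the claim on moments. They also give $c_0,C_0$ such that $\cG_0=\{\Psi\in J_0,\|v\|^2\in J_0\}$ has $\Pi(\cG_0^c)\le e^{-(2M+2)d}$.

We adapt the drift function of \citet{BKR}. With $s=S/\sqrt d$, let $V=e^{-s}$ for $s\le0$ and $V=2e^s-1$ for $s>0$. On $\cG_0$ we have $cd\le h\le Cd$ and $\bar V\le C$. For $s<0$ the transport term is at most $-c\sqrt d\,V$. For $s>0$ it is at most $C\sqrt d\,e^s$, and the bounce term is at most $\sqrt d\,s(C-e^s)$ for either sampler. Thus $LV\le\sqrt d\,(C-cV)$ on $\cG_0$.

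The $L^2(\Pi)$ norms of $V$ and $LV$ are polynomial in $d$. By Cauchy--Schwarz, their $\mu_t$-integrals over $\cG_0^c$ are $o(1)$. Since $\mu_0(V)=q_0(\bar V)\le C$, we obtain $\sup_t\mu_t(V)\le C$. Markov's inequality completes the proof.
\end{proof}

A \emph{mixture} will mean a law $\int\mu_t\,\varpi(\dif t)$, with $\varpi$ a probability measure. We call a law \emph{tame} if it is at most $d^3$ times a mixture. Tameness is preserved by $P_t$ and implies $H(\nu|\Pi)\le Cd$. Under any law bounded by a fixed power of $d$ times a mixture, a function bounded by a polynomial in $d,\|\xi\|,\|v\|$ has integral $O(d^{-k})$ over $\cG^c$ for every $k$. We call such terms negligible and absorb them without further comment.

Let $J=[c_0d/2,2C_0d]$. By Lemma \ref{lem:static}, on $J$,
\begin{equation}\label{eq:coef}
\Theta\asymp1,\quad \Theta'\asymp\frac1d,\quad A\asymp d,\quad |A'|\le C,\quad |b'|\le\frac C\tau,\quad -\frac{b(y)}{y-u_1}\asymp\frac1\tau .
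\end{equation}

\section{The convergence of the negative log-density}\label{app:cooling}

For a tame law $\nu$ we write
\[
H=H(\nu|\Pi),\qquad \Lambda=\varepsilon^{-1}+\varepsilon H,\qquad \nu_t=\nu P_t,\qquad \hat\nu=\frac1\tau\int_0^\tau\nu_t\,\dif t .
\]
By \eqref{eq:budget} and convexity, $H_v(\hat\nu)\le H/(\rho\tau)$.

\subsection{Local equilibrium}

We condition $\hat\nu$ on a noisy observation $y$ of the energy. Put
\[
\chi_y=\frac{e^{-|\Psi-y|/\sqrt d}}{2\sqrt d},\qquad p(y)=\hat\nu(\chi_y),\qquad \nu^y=\frac{\chi_y\,\hat\nu}{p(y)},
\]
so that $\hat\nu=\int\nu^y\,p(y)\dif y$. Let $\mathcal Y=\{y\in J:p(y)\ge d^{-10}\}$. Its complement has $p$-mass at most $Cd^{-9}$. For $y\in\mathcal Y$ we have $\nu^y\le d^{10}\hat\nu$, and the set $\{|\Psi-y|>\sqrt d\log^2d\}$ is negligible under $\nu^y$ in the same sense as $\cG^c$. Define
\[
\cR=\big(|h-A(\Psi)|+|B-\Theta(\Psi)A(\Psi)|\big)1_\cG .
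\]

\begin{prop}\label{prop:local}
For either sampler and any tame $\nu$,
\[
\int_{\mathcal Y}H(\nu^y|\Pi_{\Theta(y)})\,p(y)\dif y\le\ell(1+\alpha\Lambda),\qquad
\hat\nu(\cR^2)\le\ell d\,(1+\alpha\Lambda).
\]
\end{prop}

\begin{proof}
Fix $y\in\mathcal Y$ and $\theta=\Theta(y)$, and let $\EE$ denote expectation under $\nu^y$. Let $q$ be the Lebesgue density of its position marginal. Put $s=H(q|\pi_\theta)<\infty$ and $e=H_v(\nu^y)$, so that $H(\nu^y|\Pi_\theta)=s+e$.

\emph{Step 1: transport onto a sublevel set.} By Brenier's theorem, the quadratic optimal map from $q$ to the uniform law on $\Omega_y$ is $\nabla\varphi$ for a convex $\varphi$. Since $\Omega_y$ is compact and convex, we may take $\varphi$ finite on $\RR^d$ with $\nabla\varphi\in\Omega_y$ almost everywhere. Its Alexandrov Hessian satisfies $\det\nabla^2\varphi=q\vol\Omega_y$ at $q$-almost every point \citep{McCann,Villani}.

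For a positive definite matrix $T$ we have $\cN(\exp\{\frac12(I-T)[v,v]\})=(\det T)^{-1/2}$. The entropy inequality, conditionally on $\xi$, therefore gives
\[
\EE\log\det\nabla^2\varphi\le2e+\EE\,(\nabla^2\varphi-I)[v,v].
\]
Since $s=\EE[\log q+\Psi/\theta]+\log Z_\theta$, Lemma \ref{lem:static}(iii) yields
\begin{equation}\label{eq:step1}
s\le2e+C\log d+\mathcal I,\qquad \mathcal I:=\EE\Big[(\nabla^2\varphi-I)[v,v]+\frac{\Psi-y}\theta\Big].
\end{equation}
The same lemma shows that the uniform law on $\Omega_y$ has entropy at most $C\log d$ relative to $\pi_\theta$. By Talagrand's inequality and the triangle inequality, $\EE\|\xi-\nabla\varphi\|^2\le C(s+\log d)$. Consequently the vector field
\[
G=\xi-\nabla\varphi-\frac{(\Psi-y)\nabla\Psi}{B\vee c_0d}
\]
satisfies
\begin{equation}\label{eq:G}
\EE\|G\|^2\le Cs+\ell,\qquad \|G\|\le C(\sqrt d+\|\xi\|).
\end{equation}
On $\cG$, convexity of $\Psi$ gives
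\begin{equation}\label{eq:sign}
\langle G,\nabla\Psi\rangle\ge\Psi(\xi)-\Psi(\nabla\varphi)-(\Psi(\xi)-y)\ge0 .
\end{equation}

\emph{Step 2: momentum balance.} In this step we first replace $\nabla\varphi$ by a mollification. This is Lipschitz and still takes values in $\Omega_y$, so \eqref{eq:sign} and the pointwise bound in \eqref{eq:G} persist. Let
\begin{equation}\label{eq:k}
k(z)=2(z^+)^2\ \text{ for BPS},\qquad k(z)=z^+\big(z+\sqrt{\pi/2}\big)\ \text{ for FEC}.
\end{equation}
On $\cG$ we compute
\begin{align*}
L\langle G,v\rangle={}&(I-\nabla^2\varphi)[v,v]-z^2-(\Psi-y)\frac hB+2(\Psi-y)\frac{S\,\nabla^2\Psi[\nabla\Psi,v]}{B^2}\\
&-k(z)\langle G,\nabla\Psi\rangle-\rho\langle G,v\rangle .
\end{align*}
Off $\cG$ the first term is unchanged and the others are polynomially bounded, uniformly in the mollification. The fourth term is at most $\ell$ outside a negligible set. The bounce term is non-positive by \eqref{eq:sign}. Hence
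\[
\mathcal I\le\ell+\ell d^{-1/2}\,\EE\big[|B-\theta h|1_\cG\big]+\rho\,|\EE\langle G,v\rangle|-\EE\,L\langle G,v\rangle .
\]
The second term on the right is at most $\ell\sqrt{1+s+e}$ by Lemma \ref{lem:static}(ii). The third is at most $\rho(2e\,\EE\|G\|^2)^{1/2}$ by \eqref{eq:vel}. For the last, put $w=\chi_y\langle G,v\rangle$. Then
\[
|Lw-\chi_yL\langle G,v\rangle|\le\chi_y\,d^{-1/2}|S|\,|\langle G,v\rangle|,\qquad
\hat\nu(Lw)=\frac{\nu_\tau(w)-\nu_0(w)}\tau .
\]
Using \eqref{eq:vel} again, we arrive at
\begin{equation}\label{eq:step2}
\mathcal I\le\ell\sqrt{1+s+e}+(\EE\|G\|^2)^{1/2}\big(\rho\sqrt{2e}+\ell\sqrt{1+e}\big)+\partial(y),
\end{equation}
with the boundary term
\[
\partial(y)=\frac C{\tau p(y)}\sum_{t\in\{0,\tau\}}\nu_t\Big(\chi_y\,(\sqrt d+\|\xi\|)\,\|\nu_t(v|\xi)\|\Big).
\]
Now remove the mollification. The mollified Hessians are positive semidefinite and converge almost everywhere to the Alexandrov Hessian. Fatou's lemma on the left and dominated convergence on the right show that \eqref{eq:step2} holds for $\varphi$ itself.

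\emph{Step 3: conclusion.} Combining \eqref{eq:step1}, \eqref{eq:G} and \eqref{eq:step2} with Young's inequality and $\rho\ge1$ gives
\[
s+e\le\ell(1+\rho^2e)+C\partial(y).
\]
The laws $\nu^y$ and $\hat\nu$ have the same conditional law of $v$ given $\xi$, so $\int H_v(\nu^y)p(y)\dif y=H_v(\hat\nu)$. Since $\int\chi_y\dif y=1$, \eqref{eq:vel} gives $\int\partial(y)p(y)\dif y\le C\sqrt{dH}/\tau$. The first integral in the proposition is therefore at most
\[
\ell\big(1+\rho H/\tau+\sqrt{dH}/\tau\big)\le\ell\big(1+\alpha(\varepsilon H+\sqrt H)\big),
\]
and $\sqrt H\le\Lambda$. The second claim follows from the first and Lemma \ref{lem:static}(ii), because $\cR\le Cd$ and the functions $A$ and $\Theta A$ are $C$-Lipschitz on $J$.
\end{proof}

\subsection{Correction by the angular momentum}

For a function $\psi(\xi,v)$, let $\Gamma(\psi)$ be the sum, over the two kinds of event, of the event rate times the mean square jump of $\psi$.

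\begin{lem}\label{lem:corrector}
For either sampler there is a locally Lipschitz function $\psi$, polynomially bounded together with its derivatives, such that on $\cG$
\[
|\psi|\le\ell,\qquad \Gamma(\psi)\le\ell\lambda,\qquad L(\Psi+\psi)=b(\Psi)+E_1+E_2 .
\]
Here $E_1,E_2$ vanish off $\cG$, and for any tame $\nu$ and any functions $g_t(\xi)$ bounded by $1$,
\begin{equation}\label{eq:errors}
\int_0^\tau\Big(\nu_t(|E_1|)+d^{-1/2}\nu_t(|E_2|)+|\nu_t(g_tE_2)|\Big)\dif t\le\ell\sqrt{d\Lambda}.
\end{equation}
\end{lem}

\begin{proof}
In this proof $A$ and $\Theta$ are evaluated at $\Psi$, and are extended by constants outside $J$. Pointwise bounds refer to $\cG$. Proposition \ref{prop:local} gives $\hat\nu(\cR)\le\ell\sqrt{d\Lambda}$.

\emph{Bouncy Particle Sampler.} The angular momentum satisfies
\[
LS=h-2(S^+)^2-\rho S,\qquad LS^2=2Sh+\rho(B-S^2).
\]
Take $\psi=(\rho S-S^2)/(2A)$. It jumps by at most $\ell\rho/\sqrt d$ at a bounce, so $\Gamma(\psi)\le\ell\rho$. Since $S^2-2(S^+)^2=-S|S|$,
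\[
L(\Psi+\psi)=\frac{\rho(h-B)}{2A}+S\Big(1-\frac hA-\frac{\rho(|S|+\rho)}{2A}\Big)-\frac{A'}AS\psi .
\]
The part of $h$ that changes sign under reflection is $h_{\rm o}=2z\nabla^2\Psi[n,v^\perp]$. Put
\[
\omega=\Big(1-\frac{h-h_{\rm o}}A-\frac{\rho(|S|+\rho)}{2A}\Big)1_\cG,\qquad E_2=S\omega .
\]
What remains satisfies $|E_1|\le C\rho\cR/d+\ell d^{-1/2}(1+|h_{\rm o}|)$. Here $\tau=2d/\rho\le2d$, so $H_v(\hat\nu)\le H/(2d)\le C$, and \eqref{eq:vel} gives $\hat\nu(h_{\rm o}^21_\cG)\le\ell$. This bounds the first term of \eqref{eq:errors}. Together with Proposition \ref{prop:local} it also gives
\[
\hat\nu(\omega^2)\le\ell\big((1+\alpha\Lambda)/d+\alpha^2\big).
\]
The second term of \eqref{eq:errors} is thus at most $\ell\tau\hat\nu(\omega^2)^{1/2}\le\ell\sqrt{d\Lambda}$.

For the third, note that $g_t\omega$ is invariant under reflection, whereas $S$ changes sign. Hence
\[
|\nu_t(g_tE_2)|=\tfrac12\big|\Pi\big((f_t-Q^*f_t)g_tS\omega\big)\big|\le\big(2I_t\,\nu_t(|S|\omega^2)\big)^{1/2}.
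\]
By \eqref{eq:budget} and $\tau\sqrt d=d/\alpha$, the square of the time integral is at most
\[
\ell H\,\frac d\alpha\,\hat\nu(\omega^2)\le\ell\big(H/\alpha+H\Lambda+d\alpha H\big)\le\ell d\Lambda .
\]
The last step uses $1/\alpha\le2\sqrt d\le\varepsilon d$, $H\le Cd$ and $\alpha\le\varepsilon$.

\emph{Forward Event-Chain sampler.} Let
\begin{equation}\label{eq:mills}
m(s)=\sqrt{\pi/2}-s\quad(s\le0),\qquad m(s)=e^{s^2/2}\int_s^\infty e^{-r^2/2}\dif r\quad(s>0).
\end{equation}
Then $m'=-1+s^+m$ and $|m'|\le1$. Take
\[
\psi=-\frac{(S^-)^2}{2A}-\sqrt{\frac2\pi}\,(1-\sqrt\Theta)\,m\Big(\frac S{\sqrt A}\Big),
\]
regarded as a function of $(\Psi,S)$. Then $|\psi|\le\ell$, $\Gamma(\psi)\le\ell\sqrt d$, $|\partial_S\psi|\le\ell/\sqrt d$ and $|\partial_\Psi\psi|\le\ell/d$. Put $\vartheta=B/A$. Using $\EE\zeta=\sqrt{\pi/2}$ and $\EE\zeta^2=2$, we find
\[
L(\Psi+\psi)=b(\Psi)+S^+(1+\sqrt\vartheta)(\sqrt\Theta-\sqrt\vartheta)+(h-A)\partial_S\psi+S\partial_\Psi\psi+\rho(\bar\psi-\psi).
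\]
Let $E_2=\rho(\bar\psi-\psi)1_\cG$. Then $|E_1|\le\ell(1+\cR)/\sqrt d$ and $|E_2|\le\ell\rho$. Since $\tau\le C\sqrt d$, this bounds the first two terms of \eqref{eq:errors}.

The Gaussian average $\bar E_2$ is uniformly negligible. By Pinsker's inequality given $\xi$, $|\nu_t(g_tE_2)|\le\ell\rho H_v(\nu_t)^{1/2}$ up to a negligible term. By \eqref{eq:budget}, its time integral is at most $\ell\sqrt{\rho\tau H}\le\ell\sqrt{\varepsilon dH}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:cooling}}

\begin{prop}\label{prop:track}
Let $\nu\le e^R\Pi$ be a law that is carried by $\{\Psi\in J_0\}$ and is at most $d$ times a mixture. For the process started from $\nu$,
\[
\sup_{t\le\tau}\EE\big|\Psi(\xi_t)-\Phi_t(\Psi(\xi_0))\big|\le\ell\sqrt{d(\varepsilon^{-1}+\varepsilon R)} .
\]
\end{prop}

\begin{proof}
Cut $J_0$ into $O(d)$ intervals of length at most one. Those of mass below $d^{-2}$ contribute at most $C$ to the expectation. Conditioning on any other interval gives a tame law with $H\le R+2\log d$. By \eqref{eq:coef}, $\Phi_t$ maps $J_0$ into itself and is $C$-Lipschitz there for $t\le\tau$. It therefore suffices to take a tame $\nu$ carried by $\{|\Psi-y_0|\le1\}$, with $y_0\in J_0$, and to prove $\nu_t(|\Psi-y_t|)\le\ell\sqrt{d\Lambda}$ for $y_t=\Phi_t(y_0)$.

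Let $\beta(x)=\sqrt{d+x^2}$, so that $|\beta'|\le1$ and $0\le\beta''\le d^{-1/2}$. Put $W_t=\Psi+\psi-y_t$ and $g_t=\beta'(\Psi-y_t)$. On $\cG$ we have $|\beta'(W_t)-g_t|\le\ell/\sqrt d$, and hence
\begin{align*}
(\partial_t+L)\beta(W_t)&\le\beta'(W_t)\big(b(\Psi)-b(y_t)+E_1+E_2\big)+d^{-1/2}\Gamma(\psi)\\
&\le\frac C\tau\beta(W_t)+|E_1|+g_tE_2+\frac\ell{\sqrt d}\big(|E_2|+\lambda\big).
\end{align*}
Also $\nu(\beta(W_0))\le C\sqrt d$ and $\lambda\tau=d$. Gronwall's inequality and \eqref{eq:errors} give $\nu_t(\beta(W_t))\le\ell\sqrt{d\Lambda}$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cooling}]
For each integer $j\le T$, apply Proposition \ref{prop:track} to $\mu_{j\tau}$ conditioned on $\{\Psi\in J_0\}$, with $R=Md+1$. Each error is at most $\ell\sqrt\varepsilon\,d=o(d)$. The Lipschitz property of the flow allows us to add them.
\end{proof}

\section{Convergence from a warm start}\label{app:warm}

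In this appendix, norms and inner products of functions are those of $L^2(\Pi)$, and $f=f_t$ denotes the density of $\nu P_t$ \emph{minus one}. Put $g=\bar f$ and $\cD=-\frac12\frac{\dif}{\dif t}\|f\|^2$. By \eqref{eq:dissip},
\begin{equation}\label{eq:D}
\cD\ge\rho\|f-g\|^2,\qquad\text{and for FEC also}\qquad \cD\ge\tfrac12\Pi\big(|S|(f-Q^*f)^2\big).
\end{equation}

\begin{lem}\label{lem:nash}
For $1\le r\le\sqrt d$ we have $\|f_t\|^2\le3e^{-crt/\tau}\|f_0\|^2+24e^{4r}$. For $r=1$ the last term can be omitted.
\end{lem}

\begin{proof}
Let $\cL=\Delta-\langle\nabla\Psi,\nabla\rangle$, $\phi=(r-\cL)^{-1}g$ and $F=\nabla\phi$. The spectral theorem and Bochner's formula give
\[
\|F\|\le r^{-1/2}\|g\|,\qquad \|\nabla F\|\le\|\cL\phi\|\le\|g\| .
\]
Since $x/(r+x)\ge\frac12(1-e^{-x/r})$, we have $-2\langle g,\cL\phi\rangle\ge\|g\|^2-\|e^{\cL/(2r)}g\|^2$. Hypercontractivity \citep{BGL} and H\"older's inequality give $\|e^{s\cL}g\|\le\|g\|(\|g\|_{L^1}/\|g\|)^{\tanh s}$. Moreover $\|g\|_{L^1}\le2$ and $\tanh(1/(2r))\ge1/(4r)$. Distinguishing whether or not $\|g\|^2\ge4e^{4r}$, we obtain
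\begin{equation}\label{eq:macro}
\langle g,\cL\phi\rangle\le-\tfrac14\|g\|^2+e^{4r}.
\end{equation}
For $r=1$ the Poincar\'e inequality gives this without the last term.

\emph{The test function.} Let $\iota=0$ for BPS and $\iota=1$ for FEC. Let $F_n$ be the component of $F$ along $n$, and put
\[
\chi=1\wedge\sqrt{B/a_1},\qquad \eta(z)=z^3/3-z,\qquad w=F\cdot v+\iota\chi F_n\,\eta(z).
\]
Then $\bar w=0$, $\overline{vw}=F$ and $\|w\|\le C\|F\|$. Applying invariance of $\Pi$ to the product of $w$ and a function of $\xi$ shows that $\overline{Lw}=\cL\phi$. With $k$ as in \eqref{eq:k}, and since $\EE\eta(-\zeta)=0$,
\begin{align*}
Lw={}&\cL\phi+(\nabla^2\phi[v,v]-\Delta\phi)+F_n\sqrt B\,(1-k)-\rho w\\
&+\iota\Big\{\eta\,v\cdot\nabla(\chi F_n)+F_n(z^2-1)\frac{h-z\nabla^2\Psi[n,v]}{\sqrt{B\vee a_1}}-\chi F_n\sqrt B\,z^+\eta\Big\}.
\end{align*}
Its main part is
\[
w^*=F_n\sqrt{B\wedge a_1}\;j(z),\qquad j=1-k+\iota(z^2-1-z^+\eta),
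\]
where $j$ has Gaussian mean zero. Indeed, each of $\sqrt B$, $\chi\sqrt B$ and $\Delta\Psi/\sqrt{B\vee a_1}$ differs from $\sqrt{B\wedge a_1}$ by at most $X_1$. Lemma \ref{lem:static}(i), the entropy inequality and the logarithmic Sobolev inequality give $\|X_1F\|\le C(\|F\|+\|\nabla F\|)$. Also $\chi n$ is $C$-Lipschitz, and $(h-\Delta\Psi)/\sqrt d$ has bounded moments given $\xi$. Therefore
\[
\|Lw-w^*\|\le C(1+\rho/\sqrt r)\|g\| .
\]
These computations are made for $\phi\in C_c^\infty$, a core for $\cL$, and extend by continuity.

\emph{The main part.} We claim that $|\langle f,w^*\rangle|\le C(\cD\tau/r)^{1/2}\|g\|$. For BPS this follows from $|\langle f,w^*\rangle|\le C\sqrt d\,\|F\|\|f-g\|$ and \eqref{eq:D}. For FEC, $Q^*f$ does not depend on $z$, and the choice of $\eta$ ensures $|j(z)|\le C|z|(1+|z|^3)$. Hence
\[
|\langle f,w^*\rangle|^2=|\langle f-Q^*f,w^*\rangle|^2\le2\cD\,\Pi\big((w^*)^2/|S|\big)\le C\cD\sqrt d\,\|F\|^2 ,
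\]
which proves the claim.

\emph{Conclusion.} We have $\partial_tF=\nabla(r-\cL)^{-1}\nabla^*(\overline{vf})$, where $\nabla^*$ is the adjoint in $L^2(\pi_1)$. Thus $\|\partial_tF\|\le\|f-g\|$ and $|\langle f,\partial_tw\rangle|\le C\|f-g\|^2$. Since $r,\rho\le\sqrt d\le C\tau$, \eqref{eq:D} gives $(1+\rho^2/r)\|f-g\|^2\le C\cD\tau/r$. Collecting these bounds,
\begin{align*}
\frac{\dif}{\dif t}\langle f,w\rangle&=\langle g,\cL\phi\rangle+\langle f-g,Lw-w^*\rangle+\langle f,w^*\rangle+\langle f,\partial_tw\rangle\\
&\le-\tfrac18\|f\|^2+e^{4r}+C_1\cD\tau/r .
\end{align*}
Let $\mathcal H=\frac12\|f\|^2+\frac r{C_1\tau}\langle f,w\rangle$. Because $\sqrt r/\tau\to0$, it lies between $\frac14\|f\|^2$ and $\frac34\|f\|^2$. It satisfies $\dot{\mathcal H}\le\frac r{C_1\tau}(e^{4r}-\mathcal H/6)$, and integration proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:warm}]
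Initially $\|f_0\|^2\le e^R$. For $r\ge4$, Lemma \ref{lem:nash} improves a bound $\|f\|^2\le e^{10r}$ to $\|f\|^2\le e^{5r}$ in time $C\tau$. After time $C\tau\log R$ we therefore have $\|f\|^2\le e^{40}$. Now apply the lemma with $r=1$.
\end{proof}

\section{The mixing time}\label{app:cutoff}

\subsection{One step of the iteration}

Let $n_0=\lceil e^{\log^2d}\rceil$, and let $\tilde P$ be the average of $P_t$ over $t\in[\tau-\tau/n_0,\tau]$. An event occurs in $[0,s]$ with probability at most $Cs\sqrt d$. By \eqref{eq:feasible}, free flight for time $s$ moves $\mu_0$ by at most $sd^M$ in total variation. Since $P_t$ contracts that distance,
\begin{equation}\label{eq:shift}
\|\mu_0\tilde P^j-\mu_{j\tau}\|_{\TV}\to0\qquad\text{uniformly in }j\le d .
\end{equation}

A \emph{piece of scale $r$} is a measure $\nu$, of mass $|\nu|\le1$, that is dominated by a mixture, satisfies $\nu\le\exp(\varepsilon^{-1/2}r)\Pi$, and is carried by $\{\Psi\in J_0,\ |\Psi-u_1|\le\sqrt{dr}\log d\}$.

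\begin{lem}\label{lem:step}
Let $\nu$ be a piece of scale $r\ge\varepsilon^{-2}$, carried by $\{\Psi\in I\}$ for an interval $I\subset J_0$. There is a measure $\nu'\le\nu\tilde P$ with
\[
|\nu'|\ge|\nu|-\ell\varepsilon^{1/8},\qquad \nu'\le\exp(\varepsilon^{-1/4}r)\,\Pi,
\]
which is carried by $\{\Psi\in J_0,\ \operatorname{dist}(\Psi,\Phi_\tau(I))\le\varepsilon^{1/8}\sqrt{dr}\}$.
\end{lem}

\begin{proof}
If $|\nu|<1/d$, take $\nu'=0$. Otherwise normalise $\nu$; at the end we multiply by $|\nu|$ again. Proposition \ref{prop:track}, with $R=\varepsilon^{-1/2}r+\log d$, gives
\begin{equation}\label{eq:track}
\sup_{t\le\tau}\EE|\Psi(\xi_t)-\Phi_t(\Psi(\xi_0))|\le\ell\varepsilon^{1/4}\sqrt{dr}.
\end{equation}
By Markov's inequality, restricting $\nu\tilde P$ to the stated set loses mass at most $\ell\varepsilon^{1/8}$.

It remains to truncate the density. By \eqref{eq:track}, the set $\mathcal Y'=\{y\in\mathcal Y:|y-u_1|\le2\sqrt{dr}\log d\}$ has $p$-mass at least $1-\ell\varepsilon^{1/4}$. Jensen's inequality gives
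\[
\log\frac{\dif\pi_\theta}{\dif\pi_1}\le(1-1/\theta)(\Psi-u_1).
\]
With \eqref{eq:coef}, this shows $H(\nu^y|\Pi)\le H(\nu^y|\Pi_{\Theta(y)})+\ell r$ for $y\in\mathcal Y'$. Proposition \ref{prop:local} then gives $\int_{\mathcal Y'}H(\nu^y|\Pi)p(y)\dif y\le\ell r$.

Put $R'=\frac12\varepsilon^{-1/4}r$ and $\mathcal A=\{\dif\hat\nu/\dif\Pi>e^{R'}\}$, so that $\Pi(\mathcal A)\le e^{-R'}$. The entropy inequality gives $\nu^y(\mathcal A)\le(H(\nu^y|\Pi)+\log2)/R'$. Hence $\hat\nu(\mathcal A)\le\ell\varepsilon^{1/4}$.

Finally, cut $[0,\tau]$ into $n_0$ equal intervals, and let $f^{(i)}$ be the density of the average of $\nu_t$ over the $i$th one. Then $f^{(n_0)}$ is the density of $\nu\tilde P$, and $\{f^{(i)}>n_0e^{R'}\}\subset\mathcal A$. By Jensen's inequality, $\Pi((f^{(i)}-n_0e^{R'})^+)$ is non-increasing in $i$. Therefore
\[
\Pi\big((f^{(n_0)}-n_0e^{R'})^+\big)\le\frac1{n_0}\sum_i\Pi(f^{(i)}1_{\mathcal A})=\hat\nu(\mathcal A).
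\]
Since $n_0\le e^{R'}$, truncating at $e^{2R'}$ loses mass at most $\ell\varepsilon^{1/4}$.
\end{proof}

\subsection{Following the cooling law}

Let $Y_-(s)=\Phi_s(c_0d)$ and $Y_+(s)=\Phi_s(C_0d)$. Fix a sign, and write $Y=Y_\pm$ and $r(s)=(Y(s)-u_1)^2/d$. By \eqref{eq:coef},
\begin{equation}\label{eq:r}
r(0)\asymp d,\qquad -\frac{\dif}{\dif s}\log r(s)\asymp\frac1\tau .
\end{equation}

\begin{lem}\label{lem:descent}
Fix $C_2$. Let $\nu$ be a piece of scale $r(s)\ge\varepsilon^{-2}$, carried by $\{\Psi\in Y([s,s+C_2\tau])\}$. Let $j^*$ be the first integer with $r(s+j^*\tau)<\varepsilon^{-2}$. Then
\begin{equation}\label{eq:time}
s+j^*\tau=N_\pm/\lambda+O(\tau\log\log d).
\end{equation}
For each $j\le j^*$, the measure $\nu\tilde P^j$ dominates a piece of scale $r_j=r(s+j\tau)$ that has mass at least $|\nu|-\ell\varepsilon^{1/8}$ and is carried by $\{|\Psi-u_1|\ge c\sqrt{dr_j}\}$.
\end{lem}

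\begin{proof}
By \eqref{eq:r}, $j^*\le C\log d$ and $r_{j+1}\asymp r_j$. Put $\tau^\pm=\tau(1\pm1/\log d)$ and
\[
I_j=Y\big([s+j\tau^-,\ s+C_2\tau+j\tau^+]\big).
\]
These times differ from $s+j\tau$ by $O(\tau)$, so $|y-u_1|\asymp\sqrt{dr_j}$ on $I_j$. The interval $\Phi_\tau(I_j)$ lies inside $I_{j+1}$, at distance at least $c\sqrt{dr_j}/\log d\ge\varepsilon^{1/8}\sqrt{dr_j}$ from its endpoints. Also $\varepsilon^{-1/4}r_j\le\varepsilon^{-1/2}r_{j+1}$. Thus Lemma \ref{lem:step} takes a piece of scale $r_j$ on $I_j$ to a piece of scale $r_{j+1}$ on $I_{j+1}$. Induction proves the second claim.

For \eqref{eq:time}, Lemma \ref{lem:static}(i) gives $\lambda(1-\theta)/b(u(\theta))=1+O(|\theta-1|)$ on $\Theta(J)$. The flow therefore travels between two temperatures in time
\[
\frac1\lambda\int\frac{\cC(\theta)}{|\theta-1|}\,\dif\theta+O(\tau).
\]
At time $0$ we have $|\theta-1|\asymp1$, and at time $s+j^*\tau$ we have $|\theta-1|\asymp\varepsilon^{-1}d^{-1/2}$. Since $\cC\le d$, replacing these limits by those in \eqref{eq:N} changes the result by $O(\tau\log\log d)$.
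\end{proof}

\subsection{Proof of Theorem \ref{thm:cutoff}}

We use the following consequence of Proposition \ref{prop:warm}. If $\nu\le\exp(\varepsilon^{-4})\Pi$ and $|\nu|\le1$, then
\begin{equation}\label{eq:finish}
\big\|\nu\tilde P^j-|\nu|\,\Pi\big\|_{\TV}\le(\log d)^{-2}\qquad\text{for }j\ge C\log\log d .
\end{equation}
This is trivial if $|\nu|<1/d$. Otherwise apply the proposition to $\nu/|\nu|$.

\begin{proof}[Proof of Theorem \ref{thm:cutoff}]
(i) By Lemma \ref{lem:good} and \eqref{eq:r}, a cold or hot start gives mass $1-o(1)$ to $\{\Psi\in Y([0,C_2\tau])\}$ for some $C_2$. The restriction of $\mu_0$ to this set is a piece of scale $r(0)$. By Lemma \ref{lem:descent}, $\mu_0\tilde P^{j^*}$ dominates a piece of mass $1-o(1)$ and scale $r_{j^*}\asymp\varepsilon^{-2}$.

This piece is carried by $\{|\Psi-u_1|\ge c\sqrt d/\varepsilon\}$. That set has $\Pi$-probability $o(1)$, because $\Var_{\pi_1}(\Psi)\le d$. By \eqref{eq:shift}, $\|\mu_{j^*\tau}-\Pi\|_{\TV}\to1$. On the other hand, \eqref{eq:finish} applies to the piece, so the distance is $o(1)$ after $C\log\log d$ further steps. The distance is non-increasing in time, and \eqref{eq:time} gives the result.

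(ii) Let $D$ be a large constant and put $\bar r_j=C_0^2\,d\,D^{-2j}$. We construct measures $\nu^{(j)}\le\mu_0\tilde P^j$ that satisfy $\nu^{(j)}\le\exp(\varepsilon^{-1/3}\bar r_j)\Pi$ and are carried by $\{\Psi\in J_0,\ |\Psi-u_1|\le\sqrt{d\bar r_j}\}$. Start with the restriction $\nu^{(0)}$ of $\mu_0$ to $\{\Psi\in J_0\}$. While $\bar r_j\ge\varepsilon^{-3}$, split $\nu^{(j)}$ into an inner part, on which $|\Psi-u_1|\le\sqrt{d\bar r_j}/(2D)$, and two outer parts, one on each side of $u_1$.

The flow moves points towards $u_1$, so Lemma \ref{lem:step} applied to the inner part gives $\nu^{(j+1)}$.

A non-zero outer part is carried by $\{\Psi\in Y_\pm([s,s+C_2\tau])\}$ for some $s$ with $c\bar r_j\le r(s)\le\bar r_j$. It is a piece of scale $r(s)$. If $D$ is large enough, \eqref{eq:r} forces $s\ge j\tau-C\tau$. By Lemma \ref{lem:descent}, after a loss of mass $\ell\varepsilon^{1/8}$ this part satisfies the hypothesis of \eqref{eq:finish} at step $j+j^*$, where
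\[
(j+j^*)\tau\le N_\pm/\lambda+O(\tau\log\log d).
\]

The construction stops at the first $j$ with $\bar r_j<\varepsilon^{-3}$, and then \eqref{eq:finish} applies to $\nu^{(j)}$ itself. For large $D$ this happens before time $\min\{N_+,N_-\}/\lambda$, since $N_\pm\ge cd\log d$. There are $O(\log d)$ parts in all. The lost masses and the errors in \eqref{eq:finish} therefore sum to $o(1)$, and \eqref{eq:shift} completes the proof.
\end{proof}

\subsection{Proof of Corollary \ref{cor:events}}

\begin{proof}
The expected number of events up to time $T$ is $\int_0^T(\rho+\mu_t(S^+))\dif t$. Let $s=S/\sqrt{a_1}$. With $m$ as in \eqref{eq:mills}, put $w=2m(s)+s$ for BPS and $w=m(s)$ for FEC. With $\iota$ as in Appendix \ref{app:warm}, direct computation gives
\[
Lw=\sqrt{2\pi}\,S^+-\sqrt{a_1}+\frac{h-a_1}{\sqrt{a_1}}\,w'(s)+\iota\sqrt{\frac\pi2}\,S^+\Big(\sqrt{\frac B{a_1}}-1\Big)+\rho(\bar w-w).
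\]
By Lemma \ref{lem:good}, $\int_0^T\mu_t(Lw)\dif t=O(1)$. The $\mu_t$-expectation of the last three terms is bounded in modulus by $C\rho+C\sqrt{d\,x_t}$, where
\[
x_t=\mu_t\big((h/a_1-1)^2+(B/a_1-1)^2\big)\le C .
\]
By Lemma \ref{lem:descent} and \eqref{eq:shift}, for $t\ge C\tau\log\log d$ the law $\mu_t$ is within $o(1)$ in total variation of a law of entropy $o(d)$ relative to $\Pi$. Lemma \ref{lem:static}(ii) and the moment bounds of Lemma \ref{lem:good} give $x_t=o(1)$ uniformly over these times.

For $T=\tmix(\gamma)\asymp\tau\log d$, and since $\rho=o(\sqrt d)$, the expected number of events is thus $(1+o(1))\,T\sqrt{a_1/(2\pi)}$. The remaining claims follow from $a_1\asymp d$ and $d/(4\kappa^2)\le\cC\le d$.
\end{proof}

\end{document}
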